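\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Stability problem of real analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a classical theorem of Arnold, the analytic conjugacy class of a Diophantine translation of the torus $\T^d$ has codimension $d$. We prove a converse. If the analytic conjugacy class of a $C^\omega$ diffeomorphism of a closed connected $d$-manifold has finite codimension, then this codimension is at least $d$, the manifold is homeomorphic to $\T^d$, and the diffeomorphism is bi-Lipschitz conjugate to a minimal translation. In particular, \emph{no diffeomorphism of a closed manifold is $C^\omega$ stable}. The proof uses no closing lemma; it rests on recurrence in the cotangent bundle and on covering numbers of sets of analytic maps.
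\end{abstract}

\maketitle

\section{Introduction}

The basic positive result on the analytic conjugacy of diffeomorphisms is the normal form theorem of V.~I.~Arnold \cite{Arnold}, developed further by J.~Moser \cite{Moser} and M.~R.~Herman \cite[Annexe]{Herman}. Let $R_\alpha$ be the translation of $\T^d=\R^d/\Z^d$ by a Diophantine vector $\alpha$. Then every $C^\omega$ diffeomorphism $g$ close enough to $R_\alpha$ can be written as
\begin{equation}\label{arnold}
g=R_\lambda\circ h\circ R_\alpha\circ h^{-1},
\end{equation}
with $\lambda\in\R^d$ and $h$ a $C^\omega$ diffeomorphism. In this sense the conjugacy class of $R_\alpha$ has codimension $d$. Two questions arise. Is there a closed manifold with a \emph{$C^\omega$ stable} diffeomorphism, that is, one which is analytically conjugate to all its small analytic perturbations? More generally, which diffeomorphisms have a conjugacy class of finite codimension?

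The classical obstruction is given by the eigenvalues at periodic points (cf.~Smale \cite{Smale67}). It excludes stability whenever a small perturbation has a periodic point, for instance on the circle, or on manifolds of non-zero Euler characteristic \cite{Fuller}. On a general manifold this argument needs a closing lemma, and Pugh's theorem \cite{Pugh} only provides perturbations which are $C^1$ small; the case of finer topologies is Smale's tenth problem \cite{Smale98}. For the second question one would even need arbitrarily many periodic orbits. That question is a nonlinear counterpart of the conjectures of Greenfield--Wallach and Katok on the linear cohomological equation for functions; see \cite{Forni} for a survey and \cite{FFR} for homogeneous systems. To our knowledge, neither question has been answered for general diffeomorphisms.

We treat both questions on all closed manifolds, without any assumption on the dynamics. The outcome is
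\begin{center}
finite codimension $\Rightarrow$ bounded derivatives of the iterates,
\end{center}
and among the diffeomorphisms with bounded derivatives only those modelled on translations survive. The precise statement is the following (see Definition \ref{def} for the codimension).

\begin{theorem}\label{main}
Let $M$ be a closed connected $C^\omega$ manifold of dimension $d\ge1$ and $f$ a $C^\omega$ diffeomorphism of $M$. Suppose that the $C^\omega$ conjugacy class of $f$ has codimension at most $m<\infty$. Then $m\ge d$, and there is a bi-Lipschitz homeomorphism $M\to\T^d$ which conjugates $f$ to a minimal translation. In particular, $f$ is never $C^\omega$ stable.
\end{theorem}

The substitute for a periodic orbit is a covector which becomes much longer both in the future and in the past. If the derivatives of the iterates are unbounded, such covectors exist by Poincar\'e recurrence for the Liouville measure. They obstruct the linearized conjugacy equation on a positive proportion of all frequencies. We pass to the nonlinear equation by comparing covering numbers, a method due to Kolmogorov and Vitushkin (see \cite{KT}). Thus we need not assume that the conjugacy is close to the identity, nor that it depends continuously on the perturbation. The idea of reading properties of the operator $1-f_*$ on vector fields from the growth of the derivative along orbits goes back to Mather \cite{Mather} and Ma\~n\'e \cite{Mane}, who worked with continuous vector fields.

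We do not prove that the conjugacy to the translation is analytic. This point and the $C^\infty$ category are discussed in \S\ref{remarks}.

\section{Preliminaries}

\subsection{$C^\omega$ stability and codimension}

Throughout, $M$ is a closed connected $C^\omega$ manifold of dimension $d\ge1$. We embed it analytically in some $\R^q$ (Morrey \cite{Morrey}) and use the induced metric. For $r\ge1$, let $\mathcal A_r$ be the Banach space of smooth maps $u\colon M\to\R^q$ with finite norm $\sup_{k\ge0}\|\nabla^ku\|_\infty/(r^kk!)$. The union of these spaces is $C^\omega(M,\R^q)$. We give it the inductive limit topology, and we give the group $\Diff^\omega(M)$ the induced topology. This topology is finer than the $C^\infty$ topology. Hence our results remain true if ``open'' refers to the $C^\infty$ topology or to any $C^k$ topology.

\begin{definition}\label{def}
(1) A diffeomorphism $f\in\Diff^\omega(M)$ is \emph{$C^\omega$ stable} if its conjugacy class in $\Diff^\omega(M)$ is a neighborhood of $f$.\\
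(2) A \emph{counterterm with $m$ parameters} is a family $\phi=(\phi_\lambda)_{\lambda\in\R^m}$ of diffeomorphisms of $M$ such that $(\lambda,x)\mapsto\phi_\lambda(x)$ is $C^\infty$. We put
\[
\mathcal O(f,\phi)=\{\phi_\lambda\circ h\circ f\circ h^{-1} : \lambda\in\R^m,\ h\in\Diff^\omega(M)\}.
\]
The conjugacy class of $f$ has \emph{codimension at most $m$} if, for some such $\phi$, the set $\mathcal O(f,\phi)$ contains a non-empty open subset of $\Diff^\omega(M)$.
\end{definition}

A stable diffeomorphism has codimension $0$. The following three examples have no periodic points, and they represent the three cases which occur in the proof.

\vspace{5pt}
\noindent
-- {\bf \emph{Skew shift}}: The map $(x,y)\mapsto(x+\alpha,y+x)$ of $\T^2$, with $\alpha$ irrational, is minimal, and the derivatives of its iterates are unbounded.

\vspace{5pt}
\noindent
-- {\bf \emph{Rotation of the $3$-sphere}}: The map $(z,w)\mapsto(e^{2\pi i\alpha}z,e^{2\pi i\beta}w)$ of $S^3\subset\mathbb C^2$, with $\alpha$ and $\beta$ irrational, has bounded derivatives and is not minimal.

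\vspace{5pt}
\noindent
-- {\bf \emph{Diophantine translation}}: The map $R_\alpha$ has bounded derivatives and is minimal. By \eqref{arnold} its class has codimension at most $d$, so the bound $m\ge d$ in Theorem \ref{main} is attained.

\vspace{5pt}
An action of a finitely generated group by $C^\omega$ diffeomorphisms is called \emph{$C^\omega$ locally rigid} if it is analytically conjugate to every such action with sufficiently close generators.

\begin{corollary}\label{cor}
\textup{(1)} Every non-empty open subset of $\Diff^\omega(M)$ meets uncountably many conjugacy classes.\\
\textup{(2)} If $M$ is not homeomorphic to a torus, every conjugacy class in $\Diff^\omega(M)$ has infinite codimension.\\
\textup{(3)} A finitely generated group of the form $\Z*\Gamma$, in particular a non-trivial free group, has no $C^\omega$ locally rigid action on $M$.
\end{corollary}

Assertion (2) is immediate from Theorem \ref{main}. So is (3), because the image of the generator of $\Z$ can be perturbed freely. Assertion (1) is obtained together with the theorem in \S\ref{necessary}.

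\subsection{Facts on analytic vector fields and their frequencies}

The symbol $\|\cdot\|$ without subscript denotes the $L^2$ norm. Let $\Delta=\nabla^*\nabla$ be the connection Laplacian on vector fields, and let $(u_j)$ be an orthonormal basis of real eigenfields, with $\Delta u_j=\omega_j^2u_j$ and $\omega_j\ge0$. Let $E_T$ be the span of the $u_j$ with $\omega_j\le T$, and $P_T$ the orthogonal projection onto $E_T$. By Weyl's law there is a constant $C_M$ with
\begin{equation}\label{weyl}
\dim E_T\le C_MT^d\qquad(T\ge1).
\end{equation}
For $\delta>0$, let $H_\delta$ be the Hilbert space of real vector fields $X=\sum X_ju_j$ with $\|X\|_{H_\delta}^2=\sum X_j^2e^{2\delta\omega_j}<\infty$. Clearly
\begin{equation}\label{tail}
\|X-P_TX\|\le e^{-\delta T}\|X\|_{H_\delta}.
\end{equation}

\begin{theorem}[Seeley \cite{Seeley}]\label{seeley}
A vector field on $M$ is of class $C^\omega$ if and only if it belongs to $H_\delta$ for some $\delta>0$.
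\end{theorem}

The closed balls of $\mathcal A_r$ and of $H_\delta$ are compact in the $C^\infty$ topology, hence closed in $L^2$. Therefore Baire's theorem turns Theorem \ref{seeley} into two uniform statements:
\begin{enumerate}
\item each $H_\delta$ embeds continuously in some $\mathcal A_r$;
\item a set of vector fields which is bounded in some $\mathcal A_r$ is bounded in some $H_\delta$.
\end{enumerate}

For a diffeomorphism $\sigma$ of $M$, let $\sigma_*$ be its action on vector fields and $\hat\sigma\colon T^*M\to T^*M$ its cotangent lift, which covers $\sigma$ and preserves the Liouville measure. For a real function $a\in C_c^\infty(T^*M)$, let $\Op_T(a)$ be a self-adjoint semiclassical quantization of the scalar symbol $a$, with Planck constant $1/T$. It is a compact operator on complex $L^2$ vector fields, bounded uniformly in $T\ge1$.

\begin{theorem}[Semiclassical calculus; see {\cite[Chapter 14]{Zworski}}, {\cite[Chapters 8, 9]{DS}}]\label{calculus}
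The following hold as $T\to\infty$, the errors being measured in operator norm on $L^2$.
\begin{itemize}
\item[(A)] $\Op_T(a)\Op_T(b)=\Op_T(ab)+O(1/T)$, and $\beta\Op_T(a)=\Op_T(\beta a)+O(1/T)$ for real $\beta\in C^\infty(M)$.
\item[(B)] $\chi(\Delta/T^2)=\Op_T(\chi(|\xi|^2))+O(1/T)$ for real $\chi\in C_c^\infty(\R)$.
\item[(C)] If $J=\sigma_*\circ A$, where $\sigma$ is a diffeomorphism and $A$ is a smooth automorphism of the bundle $TM$ over the identity, then $J\Op_T(a)J^{-1}=\Op_T(a\circ\hat\sigma^{-1})+O(1/T)$.
\item[(D)] For $t>0$, the number $n_T$ of eigenvalues of $\Op_T(a)$ of modulus greater than $t$ satisfies
\[
d\cdot\vol\{|a|>t\}-o(1)\le(2\pi/T)^d\,n_T\le d\cdot\vol(\supp a)+o(1).
\]
\end{itemize}
The errors in \textup{(A)} and \textup{(C)} are uniform when the symbols vary in a bounded subset of $C_c^\infty(T^*M)$ and $(\sigma,A)$ varies in a $C^\infty$ compact set.
\end{theorem}

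These statements are usually formulated for functions. Since all principal symbols are scalar, the proofs apply to sections of $TM$; the factor $d$ in (D) is the rank of this bundle. Statement (D) follows by the method of moments from the trace formula $(2\pi/T)^d\operatorname{tr}\Op_T(a)^k\to d\int a^k$.

We also use the following form of Rokhlin's lemma, which requires no invariant measure.

\begin{theorem}[Marker lemma {\cite[Lemma 6.7]{KM}}]\label{marker}
For a Borel automorphism of a standard Borel space without periodic points, there is a decreasing sequence of Borel sets with empty intersection, each of which meets every orbit.
\end{theorem}

\section{Proof of Theorem \ref{main}}

\subsection{The linearized conjugacy equation}\label{linear}

In this subsection $f\in\Diff^\omega(M)$ satisfies
\begin{equation}\label{unbounded}
\sup_{n\in\Z}\|Df^n\|_\infty=\infty.
\end{equation}
Then $f^n\ne\id$ for $n\ne0$. As $f$ is analytic and $M$ is connected, the periodic points of $f$ form a set of measure zero. We prove three lemmata, of which only the last is used afterwards.

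\begin{lemma}\label{valley}
For every $D\ge1$ there are a covector $p\ne0$ over a non-periodic point and integers $n_-,n_+\ge1$ such that
\[
|\hat f^{-n_-}(p)|>D|p|\quad\text{and}\quad|\hat f^{n_+}(p)|>D|p|.
\]
\end{lemma}

\begin{proof}
The two inequalities are open conditions on $p$, so we may ignore the condition on the base point. Suppose that
\begin{equation}\label{novalley}
\min\bigl(|\hat f^{-n_-}(p)|,|\hat f^{n_+}(p)|\bigr)\le D|p|\qquad\text{for all }p\in T^*M,\ n_\pm\ge1.
\end{equation}
Then each covector has a bounded forward orbit or a bounded backward orbit. In other words, $T^*M$ is the union of the compact sets
\[
S_r^\pm=\{p : |\hat f^{\pm n}(p)|\le r\text{ for all }n\ge0\},\qquad r=1,2,\dots.
\]
We have $\hat f^{\pm1}(S_r^\pm)\subset S_r^\pm$, and $\hat f$ preserves the Liouville measure. Hence $\bigcap_{n\ge0}\hat f^{\pm n}(S_r^\pm)$ is an invariant set of finite measure, which has full measure in $S_r^\pm$. By Poincar\'e's theorem, almost every $p\in T^*M$ is recurrent in both directions of time.

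Let $p$ be such a covector and $n\in\Z$. Apply \eqref{novalley} to $\hat f^n(p)$, with $n_\pm$ chosen so that $\hat f^{n-n_-}(p)$ and $\hat f^{n+n_+}(p)$ tend to $p$. We get $|p|\le D|\hat f^n(p)|$. By continuity this holds for all $p$ and $n$. It says that $\|Df^n\|_\infty\le D$ for all $n$, contrary to \eqref{unbounded}.
\end{proof}

In the next lemma, and in the proof of Lemma \ref{rank}, the spaces of vector fields are complexified.

\begin{lemma}\label{kernel}
Let $K\ge1$ and $c>0$. There is a constant $C$ such that, for all large $T$, the inequality $\|Y\|\le C\|Y-f_*Y\|$ holds on a subspace $E'\subset E_{KT}$ of codimension at most $cT^d$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{marker} to the set of non-periodic points. Adding the periodic points, we obtain Borel sets of arbitrarily small volume which meet every orbit. Hence there is an open set $O'$ which meets every orbit and satisfies
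\[
d\,(2\pi)^{-d}\vol\{(x,\xi) : x\in O',\ |\xi|\le2K\}<c.
\]
By compactness, there are an open set $O$ with $\overline O\subset O'$ and an integer $N$ such that $M=\bigcup_{|n|\le N}f^n(O)$. Take $\beta\in C_c^\infty(O')$ with $\beta=1$ on $O$. For $|n|\le N$, the norm of $Y$ on $f^n(O)$ is comparable to the norm of $f_*^{-n}Y$ on $O$, and $\|f_*^{-n}Y-Y\|$ is at most a constant times $\|Y-f_*Y\|$. So there is $C'$ with
\begin{equation}\label{observe}
\|Y\|\le C'\bigl(\|\beta Y\|+\|Y-f_*Y\|\bigr)\qquad(Y\in L^2).
\end{equation}

Take $\chi\in C_c^\infty((-1,4K^2))$ equal to $1$ on $[0,K^2]$, and put $b(x,\xi)=\beta(x)\chi(|\xi|^2)$. For $Y\in E_{KT}$ we have $Y=\chi(\Delta/T^2)Y$. Thus Theorem \ref{calculus} (A), (B) give $\|\beta Y-\Op_T(b)Y\|=O(1/T)\|Y\|$. Let $E'$ consist of those $Y\in E_{KT}$ which are orthogonal to all eigenvectors of $\Op_T(b)$ with eigenvalue of modulus greater than $1/(4C')$. By (D) and the choice of $O'$, its codimension is at most $cT^d$ for large $T$. On $E'$ we have $\|\beta Y\|\le\|Y\|/(2C')$ for large $T$, and \eqref{observe} gives the claim with $C=2C'$.
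\end{proof}

\begin{lemma}\label{rank}
Let $K\ge1$, and let $\mathcal J$ be a family of operators $J=\sigma_*\circ A$ with $(\sigma,A)$ in a $C^\infty$ compact set. There are constants $c,C,T_*>0$ with the following property. For every $J\in\mathcal J$ and $T\ge T_*$ there is a real subspace $\mathcal N\subset E_T\oplus E_{KT}$ such that
\[
\dim\mathcal N\le\dim E_T-cT^d
\]
and
\[
\dist\bigl((W,Y),\mathcal N\bigr)\le C\,\|JW-Y+f_*Y\|\qquad\text{for all real }(W,Y)\in E_T\oplus E_{KT}.
\]
\end{lemma}

\begin{proof}
Put $L(W,Y)=JW-Y+f_*Y$. All estimates below are uniform in $J\in\mathcal J$. Choose $C_0\ge1$ such that $|\hat\sigma^{-1}(p)|\le C_0|p|$ for all $p$ and all $\sigma$ in the family. Apply Lemma \ref{valley} with $D=8C_0K$, and scale $p$ so that $|p|=1/(4C_0)$. A small open neighborhood $U$ of $p$ in $T^*M$ then has the following properties:
\begin{enumerate}
\item $|\xi|<1/2$ on $\hat\sigma^{-1}(U)$, for every $\sigma$ in the family;
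\item $|\xi|>2K$ on $\hat f^{-n_-}(U)$ and on $\hat f^{n_+}(U)$;
\item $\hat f^n(U)\cap U=\emptyset$ for $0<|n|\le n_-+n_+$.
\end{enumerate}
Take real $a_0,a_1\in C_c^\infty(U)$ with $a_0=1$ near $p$ and $a_1=1$ on $\supp a_0$. Define the uniformly bounded operators
\[
\Pi=\Op_T(a_1)\sum_{n=-n_+}^{n_--1}f_*^n.
\]

First, $\Pi$ almost annihilates $Y-f_*Y$. The sum telescopes:
\[
\Pi(Y-f_*Y)=\Op_T(a_1)\bigl(f_*^{-n_+}Y-f_*^{n_-}Y\bigr).
\]
For $Y\in E_{KT}$ write $Y=\chi(\Delta/T^2)Y$, with $\chi$ as in the preceding proof. By (2), the images of $\{|\xi|\le2K\}$ under $\hat f^{-n_+}$ and $\hat f^{n_-}$ do not meet $U$. So Theorem \ref{calculus} (A)--(C) give
\begin{equation}\label{kill}
\|\Pi(Y-f_*Y)\|=O(1/T)\,\|Y\|\qquad(Y\in E_{KT}).
\end{equation}

Next, $\Pi J$ is bounded from below on a large subspace of $E_T$. Let $Q$ be the span of the eigenvectors of $\Op_T(a_0)$ with eigenvalue of modulus greater than $1/2$. By (D), there is $c>0$ with $\dim Q\ge2cT^d$ for large $T$. Each $u\in Q$ equals $\Op_T(a_0)u'$ for some $u'$ with $\|u'\|\le2\|u\|$. By (3), (A) and (C), only the term $n=0$ contributes to $\Pi u$ at leading order, and
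\[
\|\Pi u-u\|=O(1/T)\|u\|.
\]
Take $\chi_1\in C_c^\infty((-1,1))$ equal to $1$ on $[0,1/4]$. By (1) and (A)--(C), the field $J^{-1}u$ differs from $\chi_1(\Delta/T^2)J^{-1}u\in E_T$ by $O(1/T)\|u\|$. Hence $W=P_TJ^{-1}u$ satisfies $\|\Pi JW-u\|=O(1/T)\|u\|$. For large $T$, the space $E''=P_TJ^{-1}Q\subset E_T$ therefore has dimension at least $2cT^d$, and on it $\|W\|$ is at most a constant times $\|\Pi JW\|$. Together with \eqref{kill}, this yields
\begin{equation}\label{W}
\|W\|\le C_1\bigl(\|L(W,Y)\|+\|Y\|/T\bigr)\qquad(W\in E'',\ Y\in E_{KT}).
\end{equation}

Let $E'$ be given by Lemma \ref{kernel} for the constants $K$ and $c$. For $(W,Y)\in E''\oplus E'$, that lemma and \eqref{W} give
\[
\|Y\|\le C_2\bigl(\|L(W,Y)\|+\|W\|\bigr)\le C_3\bigl(\|L(W,Y)\|+\|Y\|/T\bigr).
\]
So there is $C$ such that $\|(W,Y)\|\le C\|L(W,Y)\|$ on $E''\oplus E'$ for large $T$. This subspace has codimension at most $\dim E_T-cT^d$ in $E_T\oplus E_{KT}$. By the min-max principle, at most $\dim E_T-cT^d$ singular values of $L|_{E_T\oplus E_{KT}}$ are smaller than $1/C$. The operator $L$ is real, so we can take for $\mathcal N$ the real span of the corresponding singular vectors.
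\end{proof}

\subsection{Necessary conditions for finite codimension}\label{necessary}

Suppose that $\mathcal O(f,\phi)$ contains a neighborhood of some $g\in\Diff^\omega(M)$, where $\phi$ has $m$ parameters. We omit the sign $\circ$ when composing diffeomorphisms.

\vspace{5pt}
\noindent
{\bf Step 1: Reduction to a compact family.}
Let $\pi$ be the nearest point projection onto $M$, which is analytic near $M$. For a small vector field $X$, put $e_X(x)=\pi(x+X(x))$. By statement (1) after Theorem \ref{seeley}, $e_Xg\to g$ in $\Diff^\omega(M)$ as $X\to0$ in $H_1$. So for all $X$ in a small closed ball about $0$ in $H_1$, the map $e_X$ is a diffeomorphism, $D\pi(x+X(x))$ maps $T_xM$ isomorphically onto $T_{e_X(x)}M$, and $e_Xg\in\mathcal O(f,\phi)$.

For $r=1,2,\dots$, let $\mathcal K_r$ be the set of diffeomorphisms $h$ such that $h$ and $h^{-1}$ have norm at most $r$ in $\mathcal A_r$. These sets are $C^\infty$ compact and they exhaust $\Diff^\omega(M)$. Hence the fields $X$ in our ball for which
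\begin{equation}\label{conj}
e_Xg=\phi_\lambda hfh^{-1}
\end{equation}
has a solution with $|\lambda|\le r$ and $h\in\mathcal K_r$ form a closed subset, and these subsets cover the ball. Baire's theorem gives:
\begin{itemize}
\item[$(*)$] \emph{There are $r$ and a closed ball $\mathcal B\subset H_1$, with center $X_0$ and radius $\eta\in(0,1/2]$, such that for every $X\in\mathcal B$ the equation \eqref{conj} has a solution with $|\lambda|\le r$ and $h\in\mathcal K_r$.}
\end{itemize}
From now on we use only $(*)$. If a neighborhood of $g$ were covered by countably many conjugacy classes, the same argument would give $(*)$ with $m=0$ for one of them. Thus Corollary \ref{cor} (1) also follows from the conclusion $m\ge d$.

Let $Z$ be the set of all solutions $z=(X,\lambda,h)$ of \eqref{conj} with $X\in\mathcal B$, $|\lambda|\le r$ and $h\in\mathcal K_r$. It is $C^\infty$ compact. For two elements $z$ and $z'=(X',\lambda',h')$ of $Z$, put
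\[
k=h^{-1}h',\qquad\gamma=kfk^{-1}f^{-1},\qquad\sigma_z=h^{-1}\phi_\lambda^{-1}e_X.
\]
Eliminating $g$ from the two equations \eqref{conj}, we find $\gamma\sigma_z=h^{-1}\phi_{\lambda'}^{-1}e_{X'}$. Taylor's formula in $(X',\lambda')$ then gives, for maps with values in $\R^q$ and uniformly on $M\times Z\times Z$,
\begin{equation}\label{first}
\gamma=\id+J_z(X'-X)+I_z(\lambda'-\lambda)+O\bigl(\|X'-X\|_\infty^2+|\lambda'-\lambda|^2\bigr).
\end{equation}
Here $I_z$ is a linear map from $\R^m$ to smooth vector fields, and
\[
J_z=(\sigma_z)_*\circ A_z,\qquad A_z(x)=De_X(x)^{-1}\circ D\pi(x+X(x))|_{T_xM}.
\]
The objects $I_z$, $\sigma_z$ and $A_z$ depend continuously on $z$ in the $C^\infty$ topology.

\vspace{5pt}
\noindent
{\bf Step 2: The derivatives of the iterates are bounded.}
Assume \eqref{unbounded}. We show that $Z$ is too small to project onto $\mathcal B$. Diameters in $Z$ refer to the pseudometric
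\[
\rho(z,z')=\|X'-X\|+\|h'-h\|,
\]
for which $Z$ is totally bounded.

Let $Y(x)$ be the orthogonal projection of $k(x)-x$ to $T_xM$. Since $h,h'\in\mathcal K_r$, the vector fields $Y=Y(z,z')$ form a bounded subset of some $\mathcal A_{r'}$, hence of some $H_\delta$ with $\delta\le1$. Taylor's formula gives
\[
\gamma=\id+Y-f_*Y+O(\|k-\id\|_{C^1}^2),\qquad h'-h=Dh\cdot Y+O(\|k-\id\|_\infty^2).
\]
We have $\|Y\|\le\|k-\id\|=O(\rho)$. On a $C^\infty$ bounded set of maps $u$, interpolation gives $\|u\|_{C^1}=O(\|u\|^{3/4})$. We apply this to $k-\id$ and $X'-X$, and compare with \eqref{first}:
\begin{align}
\|J_z(X'-X)-Y+f_*Y\|&=O\bigl(\rho(z,z')^{3/2}+|\lambda'-\lambda|\bigr),\label{second}\\
\|h'-h-Dh\cdot Y\|&=O\bigl(\rho(z,z')^{3/2}\bigr).\label{third}
\end{align}

Let $c$ and $T_*$ be given by Lemma \ref{rank} for $K=1/\delta$ and the family $(J_z)_{z\in Z}$. Let $R>1$ be a large number, to be fixed at the end, and put
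\[
\tau_i=R^{-i},\qquad T_i=(i+2)\log R,\qquad\nu_i=\dim E_{T_i}\qquad(i\ge0).
\]
Choose $i_0\ge4$ with $T_{i_0}\ge\max(T_*,1)$. The constants $C_4\ge1$ and $C_5\ge1$ below are independent of $R$, $i$ and $n$.

Let $i_0\le i<n$, and let $S\subset Z$ be a non-empty set of diameter at most $\tau_i$ on which $\lambda$ varies by at most $\tau_n^2$. We claim that
\begin{equation}\label{split}
S\text{ is a union of at most }(C_5R)^{\nu_i-cT_i^d}\text{ sets of diameter at most }\tau_{i+1}.
\end{equation}
Fix $z\in S$, and for $z'\in S$ put
\[
w(z')=\bigl(P_{T_i}(X'-X),\,P_{KT_i}Y(z,z')\bigr)\in E_{T_i}\oplus E_{KT_i}.
\]
By \eqref{tail}, both truncation errors are $O(e^{-T_i})=O(\tau_i/R^2)$. Moreover $\tau_n^2\le\tau_i^{3/2}\le\tau_i/R^2$. Let $\mathcal N$ be the subspace given by Lemma \ref{rank} for $J_z$ and $T_i$. From \eqref{second} and \eqref{third} we obtain, for $z',z''\in S$,
\begin{gather*}
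\|w(z')\|\le C_4\tau_i,\qquad\dist(w(z'),\mathcal N)\le C_4\tau_i/R^2,\\
\rho(z',z'')\le C_4\bigl(\|w(z')-w(z'')\|+\tau_i/R^2\bigr).
\end{gather*}
The ball of radius $C_4\tau_i$ in $\mathcal N$ is covered by at most $(C_5R)^{\dim\mathcal N}$ balls of radius $\tau_{i+1}/(4C_4)$. Divide $S$ according to which of these balls contains the orthogonal projection of $w(z')$ to $\mathcal N$. Each part has diameter at most $\tau_{i+1}\bigl(1/2+C_4(2C_4+1)/R\bigr)$. This proves \eqref{split} when $R\ge2C_4(2C_4+1)$.

In the following asymptotics $R$ is fixed and $n\to\infty$. Divide $Z$ into $O(R^{2mn})$ sets of diameter at most $\tau_{i_0}$ on which $\lambda$ varies by at most $\tau_n^2$. Then apply \eqref{split} for $i=i_0,\dots,n-1$, and project to $\mathcal B$. By $(*)$, the least number $N_n$ of sets of $L^2$ diameter at most $\tau_n$ needed to cover $\mathcal B$ satisfies
\begin{equation}\label{upper}
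\log N_n\le\log(C_5R)\sum_{i<n}(\nu_i-cT_i^d)+O(n).
\end{equation}
On the other hand, $P_{T_{n-1}}\mathcal B$ is an ellipsoid of dimension $\nu_{n-1}=O(n^d)$ with semi-axes $\eta e^{-\omega_j}$. Comparing its volume with that of a ball of radius $\tau_n$, we get
\[
\log N_n\ge\sum_{\omega_j\le T_{n-1}}(n\log R-\omega_j+\log\eta).
\]
For each $j$ in this sum, the number of indices $0\le i<n$ with $\omega_j\le T_i$ is at most $n+2-\omega_j/\log R$. Therefore
\begin{equation}\label{lower}
\log N_n\ge\log R\sum_{i<n}\nu_i-O(n^d).
\end{equation}
By \eqref{upper}, \eqref{lower} and \eqref{weyl},
\[
c\log(C_5R)\sum_{i<n}T_i^d\le C_M\log C_5\sum_{i<n}T_i^d+O(n^d).
\]
The sum grows like $n^{d+1}$, so $c\log(C_5R)\le C_M\log C_5$. This is false for large $R$. Hence $\sup_n\|Df^n\|_\infty<\infty$.

\vspace{5pt}
\noindent
{\bf Step 3: There are at most $m$ independent phases.}
By Step 2 and Ascoli's theorem, the uniform closure $G$ of $\{f^n:n\in\Z\}$ is a compact abelian group of uniformly bi-Lipschitz homeomorphisms of $M$. Averaging the volume over $G$, we obtain an invariant measure $\mu$ whose density lies between two positive constants.

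Call a Lipschitz map $\psi\colon M\to\R/\Z$ a \emph{phase} if $\psi\circ f-\psi$ is constant. By Rademacher's theorem, $d\psi$ is a bounded measurable $1$-form. We claim that the differentials of the phases span a real vector space of dimension at most $m$.

Suppose that $d\psi_1,\dots,d\psi_{m+1}$ are linearly independent, and put
\[
\ell(V)=\Bigl(\int_Md\psi_s(V)\,d\mu\Bigr)_{1\le s\le m+1}.
\]
This is a continuous surjection from $L^2$ vector fields to $\R^{m+1}$, and so is $\ell\circ J_z$ for every $z\in Z$. The union of the spaces $E_T$ is dense in $L^2$, and $Z$ is compact. Hence there is a single $T$ such that $\ell\circ J_z$ is surjective on $E_T$ for all $z\in Z$. Put $\nu=\dim E_T$ and $Z_T=\{z\in Z:X\in X_0+E_T\}$. For each $z$, the space
\[
\mathcal N_z=\{(W,\kappa)\in E_T\oplus\R^m:\ell(J_zW+I_z\kappa)=0\}
\]
has dimension $\nu-1$.

Let $z_j$ and $z_j'$ be sequences in $Z_T$ with the same limit $z$. Suppose that the norm $t_j$ of $(X_j'-X_j,\lambda_j'-\lambda_j)$ is positive, and that $t_j^{-1}(X_j'-X_j,\lambda_j'-\lambda_j)$ converges to $(W,\kappa)$. We show that $(W,\kappa)\in\mathcal N_z$. Let $k_j$ and $\gamma_j$ be associated with $(z_j,z_j')$ as in Step 1. Then $k_j\to\id$ in $C^1$, and by \eqref{first}
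\[
\gamma_j=\id+t_j(V+o(1))\ \text{ uniformly},\qquad V=J_zW+I_z\kappa.
\]
Let $\psi$ be a phase. We regard the difference of its values at nearby points as a small real number, and we put $v_j=\psi\circ k_j-\psi$. Since $\gamma_jfk_j=k_jf$ and $\psi\circ f-\psi$ is constant,
\[
(\psi\circ\gamma_j-\psi)\circ fk_j=v_j\circ f-v_j.
\]
The right-hand side has integral zero with respect to $\mu$. Thus
\[
\int_M\frac{\psi\circ\gamma_j-\psi}{t_j}\,d\mu_j=0,\qquad\mu_j=(fk_j)_*\mu.
\]
The integrands are uniformly bounded, and they converge to $d\psi(V)$ wherever $\psi$ is differentiable. The density of $\mu_j$ converges in $L^1$ to that of $f_*\mu=\mu$, because $k_j\to\id$ in $C^1$. Hence $\int d\psi(V)\,d\mu=0$, and so $(W,\kappa)\in\mathcal N_z$.

It follows that each $z\in Z_T$ has a neighborhood in $Z_T$ in which the orthogonal projection to $\mathcal N_z$ shortens the difference of any two pairs $(X,\lambda)$ by a factor of at most $2$. The fields $X$ occurring in this neighborhood thus form a Lipschitz image of a subset of $\R^{\nu-1}$, which is a null set in $X_0+E_T$. Finitely many such neighborhoods cover $Z_T$. But by $(*)$ the projection of $Z_T$ is $\mathcal B\cap(X_0+E_T)$, which has positive measure. This contradiction proves the claim.

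\vspace{5pt}
\noindent
{\bf Step 4: The manifold is a torus.}
The maximum of the Riemannian distance over the translates of a pair of points by $G$ is a $G$-invariant metric, bi-Lipschitz equivalent to the original one. Suppose that $G$ is not transitive. Then the distance $u$ to a fixed $G$-orbit, in this metric, is an invariant Lipschitz function whose range is a non-trivial interval. The functions $u,u^2,u^3,\dots$, taken modulo $1$, are phases. Their differentials are linearly independent, since a Lipschitz function on $M$ with vanishing differential is constant. This contradicts Step 3.

So $G$ is transitive. Being abelian, it acts freely, and it is homeomorphic to $M$. A compact connected abelian group which is locally Euclidean is a torus \cite{Pontryagin}. Thus $G\cong\T^d$. Write the action as $t\cdot x$, and let $\theta=(\theta_1,\dots,\theta_d)\colon M\to\T^d$ be the inverse of an orbit map. Then $\theta(t\cdot x)=\theta(x)+t$. The homeomorphism $\theta$ conjugates $f$ to a translation, which is minimal because the powers of $f$ are dense in $G$.

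Let $v\colon M\to\mathbb C$ be a smooth function with $\|v-e^{2\pi i\theta_s}\|_\infty<1$. The function
\[
x\mapsto\int_{\T^d}v(t\cdot x)\,e^{-2\pi it_s}\,dt
\]
is Lipschitz, and it is a non-zero constant multiple of $e^{2\pi i\theta_s}$. Hence $\theta$ is Lipschitz, and $\theta_1,\dots,\theta_d$ are phases. Their differentials are linearly independent, because $\theta$ is an open map. Step 3 now gives $m\ge d$.

Finally, $\theta(M)$ has positive measure. By the area formula there is a point $x_0$ at which $\theta$ is differentiable with invertible derivative. Therefore $\dist(x_0,t\cdot x_0)=O(|t|)$ as $t\to0$. Since $G$ is abelian, transitive and uniformly Lipschitz, the same estimate holds uniformly at all points of $M$. This means that $\theta^{-1}$ is Lipschitz, and Theorem \ref{main} is proved. \qed

\subsection{Remarks on functional parameters and on sufficient conditions}\label{remarks}

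Step 2 used the parameter $\lambda$ only through two properties of the set of diffeomorphisms $\phi_\lambda$, $|\lambda|\le r$. It is $C^\infty$ compact, and it can be covered by $\exp(o(|\log\tau|^{d+1}))$ sets of uniform diameter $\tau$. For any set with these properties, the term $|\lambda'-\lambda|$ in \eqref{second} is replaced by the uniform distance of the two counterterms, the term $O(n)$ in \eqref{upper} becomes $o(n^{d+1})$, and the contradiction remains. Bounded sets of holomorphic functions of $d-1$ variables, restricted to a compact subset of their domain, have covering numbers $\exp(O(|\log\tau|^d))$ \cite{KT}. So under \eqref{unbounded} even counterterms which depend in a Lipschitz way on such functions do not suffice.

Theorem \ref{main} decides the stability question, and it determines the topological type of the manifold and of the dynamics in finite codimension. It gives a necessary condition for finite codimension, while \eqref{arnold} gives a sufficient one, namely analytic conjugacy to a Diophantine translation. We have not determined whether finite codimension forces $\theta$ to be analytic, nor which arithmetic condition it imposes on the translation. For related questions on the regularity of conjugacies to translations, see \cite{FK}.

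Our proof does not apply to $C^\infty$ conjugacies of $C^\infty$ diffeomorphisms. In Step 2, the perturbation and the conjugacy are approximated to the same accuracy with frequencies up to $T$ and $KT$ respectively, for a fixed $K$. This is where Theorem \ref{seeley} enters, and no such $K$ is available for smooth maps.

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I.~Arnold, \emph{Small denominators I. Mappings of the circle onto itself}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{25} (1961), 21--86.

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, London Math. Soc. Lecture Note Ser. 268, Cambridge Univ. Press, 1999.

\bibitem{FK} B.~Fayad and R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem{FFR} L.~Flaminio, G.~Forni and F.~Rodriguez Hertz, \emph{Invariant distributions for homogeneous flows and affine transformations}, J. Mod. Dyn. \textbf{10} (2016), 33--79.

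\bibitem{Forni} G.~Forni, \emph{On the Greenfield--Wallach and Katok conjectures in dimension three}, Contemp. Math. \textbf{469} (2008), 197--213.

\bibitem{Fuller} F.~B.~Fuller, \emph{The existence of periodic points}, Ann. of Math. \textbf{57} (1953), 229--230.

\bibitem{Herman} M.~R.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem{KM} A.~S.~Kechris and B.~D.~Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem{KT} A.~N.~Kolmogorov and V.~M.~Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk \textbf{14} (1959), no.~2, 3--86.

\bibitem{Mane} R.~Ma\~n\'e, \emph{On infinitesimal and absolute stability of diffeomorphisms}, Dynamical Systems -- Warwick 1974, Lecture Notes in Math. 468, Springer, 1975, 151--161.

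\bibitem{Mather} J.~N.~Mather, \emph{Characterization of Anosov diffeomorphisms}, Indag. Math. \textbf{30} (1968), 479--483.

\bibitem{Morrey} C.~B.~Morrey, \emph{The analytic embedding of abstract real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 159--201.

\bibitem{Moser} J.~Moser, \emph{A rapidly convergent iteration method and non-linear differential equations II}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1966), 499--535.

\bibitem{Pontryagin} L.~S.~Pontryagin, \emph{Topological groups}, 2nd ed., Gordon and Breach, 1966.

\bibitem{Pugh} C.~C.~Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967), 956--1009.

\bibitem{Seeley} R.~T.~Seeley, \emph{Eigenfunction expansions of analytic functions}, Proc. Amer. Math. Soc. \textbf{21} (1969), 734--738.

\bibitem{Smale67} S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

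\bibitem{Smale98} S.~Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998), no.~2, 7--15.

\bibitem{Zworski} M.~Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
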